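\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\title[Global attraction for the Schr\"odinger-Newton system]
{Global attraction to stationary states\\ for the Schr\"odinger-Newton system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
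We prove that, for a Baire generic external potential, every finite energy solution of the
Schr\"odinger-Newton system relaxes to the set of stationary states. No smallness, symmetry or
spectral assumption is made, and confining potentials are included. As a consequence, in such
potentials no soliton can follow a periodic Newtonian orbit for all time.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
This paper deals with the large time behaviour of the Schr\"odinger-Newton system. Once the
gravitational potential is eliminated, the system reads
\begin{equation}\label{eq:SN}
i\eps\partial_t u^\eps=-\frac{\eps^2}{2}\Delta u^\eps+V(x)u^\eps
-\frac1{\eps^2}\Big(\frac1{|x|}*|u^\eps|^2\Big)u^\eps\qquad\text{in }\R\times\R^3,
\end{equation}
where $\eps>0$ and $V$ is a real external potential. It appears in Pekar's theory of the polaron
\cite{pekar}, in Choquard's model of a plasma \cite{lieb}, and in Penrose's proposal \cite{penrose}
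that gravity reduces quantum states to stationary ones. If $V$ is continuous and bounded from
below, every datum in $H^1$ with $\int|V||u^\eps|^2<\infty$ generates a global solution, which
conserves mass and energy and is bounded in $H^1$ (cf.\ \cite{cazenave}). These are the solutions of
\eqref{eq:SN} that we consider. A \emph{standing wave} is a solution $e^{-i\lambda t}\phi(x)$ with
$\lambda\in\R$, and its profile $\phi$, possibly zero, is a \emph{stationary state}.

Let $\varphi$ be the positive radial solution of
$-\frac12\Delta\varphi+\varphi=(|x|^{-1}*\varphi^2)\varphi$, and let
$\|\cdot\|^2_{\mathcal H_\eps}=\eps^{-1}\|\nabla\cdot\|_2^2+\eps^{-3}\|\cdot\|_2^2$.
D'Avenia and Squassina \cite{DS}, following Bronski and Jerrard \cite{BJ} and Keraani
\cite{keraani}, showed that a solution which starts as a soliton
$\varphi((x-x_0)/\eps)e^{iv_0\cdot x/\eps}$ stays ${\mathcal O}(\eps)$-close in $\mathcal H_\eps$,
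on bounded time intervals, to a soliton moving according to $\ddot x=-\nabla V(x)$. See
\cite{FTY,FGJS,DV} for related results. For local equations with a small potential, Bambusi and
Maspero \cite{BM} showed that the soliton keeps its mechanical energy for longer than any inverse power
of the small parameter. It is then natural to ask what happens on the whole half-line
$[0,\infty)$. One expects that a trapped soliton radiates and finally comes to rest, see the
discussion in \cite{FTY,FL}. For local equations this is known close to equilibrium, under spectral
assumptions and a Fermi golden rule \cite{GS,SW}.

The question is a special case of the soliton resolution conjecture \cite{tao-why}. Its local form
is the global attraction conjecture of Komech \cite{KKo}: for a generic $U(1)$-invariant Hamiltonian
equation, \emph{every} finite energy solution converges locally to standing waves. Attraction to the
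set of standing waves is known for Klein-Gordon and Dirac equations whose nonlinearity is concentrated at
points or has finite rank, see \cite{KK,KKo}. The proofs use the Titchmarsh convolution theorem, which
needs a compact time spectrum, and it is pointed out in \cite{KKo} that they do not apply to
Schr\"odinger equations. Comech \cite{comech} proved, for a class of local nonlinearities, that
solutions with compact spectrum are standing waves, and left open whether radiationless solutions
have this property. For large solutions of non-integrable Schr\"odinger equations one has the compact
attractors of Tao \cite{tao-attr}, the weakly localized states of Liu and Soffer \cite{LS} and the
ionization bounds of Lenzmann and Lewin \cite{LL}. These works do not identify the part of the
solution that stays behind.

Here we identify it for \eqref{eq:SN}. The nonlinearity is left untouched, and only the external
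potential is taken generic. The main tool is the following rigidity statement.

\begin{theorem}\label{thm:rigid}
Let $b>0$ and $0<\alpha\le1/100$. There is a dense $G_\delta$ subset $\mathcal W$ of the real
Schwartz space such that, if
\begin{equation}\label{eq:V}
V=b\jb x^{-\alpha}+W,\qquad W\in\mathcal W,
\end{equation}
then, for every $\eps>0$, each solution of \eqref{eq:SN} whose orbit $\{u^\eps(t):t\in\R\}$ is
relatively compact in $L^2$ is a standing wave.
\end{theorem}

\noindent
The wells of $W$ are arbitrary and $b$ may be as small as we please. The tail in \eqref{eq:V}
prevents gravity from holding mass at arbitrarily large distances. We have not tried to optimize the
range of $\alpha$.

We say that a solution \emph{relaxes along} a set $\mathcal D\subset\R$ if all the weak $H^1$ limit
points of $u^\eps(t)$, as $|t|\to\infty$ in $\mathcal D$, are stationary states. Then $u^\eps(t)$
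converges to the set of stationary states in $L^2_{\rm loc}$. For $0\le k\le\infty$, let $C^k_0$ be
the space of real functions which vanish at infinity with their derivatives up to order $k$. Let
$\mathcal V$ be the set of \emph{traps}, that is of smooth $V$ with $V(x)\to+\infty$ as
$|x|\to\infty$. It is complete for the sum of $\|e^{-V_1}-e^{-V_2}\|_\infty$ and the usual metric of
$C^\infty(\R^3)$. Our main result is the following.

\begin{theorem}\label{thm:attr}
The following statements hold, for all $\eps>0$ at once.
\begin{enumerate}[label=\rm(\roman*)]
\item If $V$ is as in \eqref{eq:V}, every solution of \eqref{eq:SN} relaxes along $\mathcal D=\R$.
\item For $V$ in a dense $G_\delta$ subset of $C^k_0$, every solution relaxes along a set
$\mathcal D$ of density one.
\item For $V$ in a dense $G_\delta$ subset of $\mathcal V$, every solution relaxes along a set
$\mathcal D$ of density one. Along $\mathcal D$ it converges in $L^2(\R^3)$ to the set of stationary
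states with the same mass.
\end{enumerate}
\end{theorem}

\noindent
In case (iii) no mass can escape and the linear spectrum is discrete, yet the whole mass condenses.
Thus a generic trap carries no periodic, quasi-periodic or almost periodic solutions besides the
standing waves. Moreover, an orbit is not relatively compact in the energy space unless its mass and
energy are those of a stationary state. For soliton dynamics we obtain the following answer.

\begin{corollary}\label{cor:dyn}
Let $V$ be as in one of the cases of Theorem~\ref{thm:attr} and let $\eps>0$. Assume that $x(t)$ and
$v(t)$ are bounded and that a solution satisfies
\[
\inf_{\theta\in\R}\Big\|u^\eps(t,x)-e^{i\theta}\varphi\Big(\frac{x-x(t)}\eps\Big)
e^{iv(t)\cdot x/\eps}\Big\|_{\mathcal H_\eps}\le\delta\le1\qquad\text{for all }t\ge0 .
\]
Then $\limsup_{\mathcal D\ni t\to\infty}|v(t)|\le C\delta$, with an absolute constant $C$. In
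particular, along a nonconstant periodic Newtonian orbit, the supremum of the error over
$[0,\infty)$ is bounded from below independently of $\eps$ and of the datum.
\end{corollary}

\noindent
We do not treat $V=0$ or short range potentials. We do not describe the mass that escapes to
infinity, and we prove convergence to the set of stationary states, not to a single orbit.

Theorem~\ref{thm:rigid} is proved in Section~\ref{sec:rigid} in three steps. First, compact
solutions decay fast and are analytic in time. This is in the spirit of the monotonicity arguments
of Martel and Merle \cite{MM} and of the regularity results in \cite{HR,LaLo}. The attractive
interaction is handled by testing the virial inequality at a maximum point, where the density is
automatically small. Second, a tiny term of very high angular momentum added to $V$ turns the high
temporal frequencies of the solution into radiation that nothing else can cancel, so these
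frequencies must be absent. The idea that generic perturbations make nonstationary bound states
radiate goes back to Sigal \cite{sigal}. Our argument is not perturbative in the solution, and is
closer to \cite{FH} and to the proof that corners always scatter \cite{BPS}. Third, in place of the
Titchmarsh theorem, we study the poles of $|u|^2$ in complex time, as in the Painlev\'e test
\cite{WTC}. Theorem~\ref{thm:attr} and Corollary~\ref{cor:dyn} are proved in Section~\ref{sec:attr}.
There we pass from \eqref{eq:V} to the other classes by a category argument of the type used by
Simon \cite{simon}.

\subsection*{Notations}
\begin{enumerate}
\item $\jb x=(1+|x|^2)^{1/2}$, $\cG(x)=1/(4\pi|x|)$ and $\C_+=\{\operatorname{Im}t>0\}$.
The dot product is complex bilinear.
\item $D=i\partial_t$. The \emph{spectrum} of a function of $t$ is the support of its Fourier
transform, normalized so that $e^{-i\tau t}$ has spectrum $\{\tau\}$. A bounded $f$ has spectrum in
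$(-\infty,\tau]$ if and only if $e^{i\tau t}f\in H^\infty(\C_+)$.
\item $(r,\theta,z)$ are cylindrical coordinates, and $f_n$ is the component of $f$ proportional to
$e^{in\theta}$. Given two radii $r,r'$, we call $r_<$ the smaller and $r_>$ the larger.
\item $\zeta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. The function $A$ is smooth and convex
on $\R$, with $A(s)=\max(s,0)$ for $|s|\ge1$.
\item $\mathcal D$ has density one if $|\mathcal D\cap[-T,T]|/2T\to1$ as $T\to\infty$.
\item Unless otherwise stated, $C,c>0$ depend only on $\alpha$ and on the bound $\Lambda$ below.
\end{enumerate}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

\subsection{Preliminary tools}

\subsubsection{The rescaled problem}
Setting $u^\eps(t,x)=\eps^2(8\pi)^{-1/2}u(\eps t/2,x)$, $\gamma=2/\eps^2$ and $Q=\gamma V$, we get
\begin{equation}\label{eq:u}
i\partial_tu+\Delta u=(Q-\Phi)u,\qquad\Phi=\cG*\rho,\qquad\rho=|u|^2 .
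\end{equation}
We write $\cN(f,g,h)=(\cG*(f\bar g))h$. Hardy's inequality and $\jb x\le\jb y+|x-y|$ give
\begin{equation}\label{eq:hardy}
\begin{gathered}
\|\cG*(fg)\|_\infty\le C\|f\|_2\|\nabla g\|_2,\qquad
\|\jb x\,\cG*(fg)\|_\infty\le C\|\jb xf\|_2\|g\|_{H^1},\\
\|\cN(f,g,h)\|_2\le C\|f\|_2\|g\|_2\|\nabla h\|_2 .
\end{gathered}
\end{equation}
For continuous $Q$, a \emph{bounded solution} of \eqref{eq:u} is a distributional solution in
$L^\infty(\R,H^1)$. If $Q$ is bounded, it is the usual $C(\R,H^1)$ solution, because by
\eqref{eq:hardy} the nonlinearity is Lipschitz in $L^2$ on bounded subsets of $H^1$. Convergence of
solutions always means convergence in $L^2_{\rm loc}$, locally uniformly in time. By the theorems of Rellich
and Ascoli, if $Q_j\to Q$ locally uniformly, then solutions $u_j$ with potentials $Q_j$ and a common
$H^1$ bound have a convergent subsequence. The limit solves \eqref{eq:u}, since the mass at distance
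larger than $R$ contributes ${\mathcal O}(1/R)$ to $\Phi$. The functional
\[
d(u)=\int_0^1\min_{\theta\in\R}\big\|e^{-|x|}\big(u(t)-e^{i\theta}u(0)\big)\big\|_2\,dt
\]
is continuous along such sequences. If $d(u)=0$, then $\Phi$ is constant on $[0,1]$ and the equation
gives $u(t)=e^{-i\lambda t}u(0)$ there, with $\lambda\in\R$. So $u(0)$ is a stationary state.

Given $\Lambda\ge1$, we call $Q$ \emph{admissible} if, for some $b_Q\in[1/\Lambda,\Lambda]$ and with
$U=b_Q\jb x^{-\alpha}$,
\[
Q\in C^{60},\qquad|\partial^\beta(Q-U)|\le\Lambda\jb x^{-2}\quad\text{for }|\beta|\le60 .
\]
We denote by $\cK_\Lambda(Q)$ the set of solutions such that $\sup_t\|u(t)\|_{H^1}\le\Lambda$ and
\[
\mu(R):=\sup_{t\in\R}\int_{|x|\ge R}\rho\to0\qquad\text{as }R\to\infty .
\]

\subsubsection{The virial inequality}
Let $Q$ be admissible and let $u$ be a bounded solution. Its current
$\mathbf j=2\operatorname{Im}(\bar u\nabla u)$ satisfies
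$\partial_t\rho+\operatorname{div}\mathbf j=0$.

\begin{lemma}\label{lem:virial}
Let $a(\xi,x)$ be smooth and jointly convex in $x$ and in a finite dimensional parameter $\xi$. Assume that its
derivatives of orders $1$ to $4$ are bounded, locally uniformly in $\xi$. If $\xi(t)$ is a $C^2$ curve,
then $J=\int(\xi'\cdot\partial_\xi a\,\rho+\nabla a\cdot\mathbf j)$ is of class $C^1$ and
\[
J'\ge\int\big(\xi''\cdot\partial_\xi a-\Delta^2a-2\nabla a\cdot\nabla Q\big)\rho
-\iint\frac{|\nabla a(x)-\nabla a(x')|}{4\pi|x-x'|^2}\rho(x)\rho(x').
\]
\end{lemma}

\begin{proof}
By the usual virial identity, $J'$ is the sum of
$\int(\xi''\cdot\partial_\xi a-\Delta^2a-2\nabla a\cdot\nabla(Q-\Phi))\rho$ and of the integral of
the Hermitian form $D^2_{\xi,x}a$ evaluated at $(\xi'u,-2i\nabla u)$. The latter is nonnegative. It
remains to symmetrize the term containing $\nabla\Phi$.
\end{proof}

\subsubsection{Unique continuation}
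The next lemma is an elementary case of unique continuation with partially analytic coefficients,
cf.\ \cite{tataru}.

\begin{lemma}\label{lem:uc}
Let $Y$ be bounded and holomorphic in $|\operatorname{Im}t|<\sigma$, with values in
$C^2_b(\R^3,\C^k)$. Assume that $\Delta Y=B_1\partial_tY+B_0Y$, where the matrices $B_j(t,x)$ are
bounded and holomorphic in $t$. If $Y$ vanishes for all $t$ on a ball $|x-x_0|<R_1$, then $Y=0$.
\end{lemma}

\begin{proof}
We may assume $\sigma<1$ and replace $Y$ by $Y/(t+i)$. Let $\mathsf H$ be the Hardy space $H^2$ of the
strip $|\operatorname{Im}t|<\sigma/4$. Since $Y(\cdot,x)$ is bounded in the Hardy space of the strip
$|\operatorname{Im}t|<3\sigma/4$, splitting at the frequency $|\tau|=\lambda^{5/4}$ gives
\[
\|\Delta Y(\cdot,x)\|_{\mathsf H}\le C\lambda^{5/4}\|Y(\cdot,x)\|_{\mathsf H}
+Ce^{-\sigma\lambda^{5/4}/4},\qquad\lambda\ge1 .
\]
Fix $R_2>R_1$. If $L$ is large and $\psi=e^{-L|x-x_0|^2}$, the Carleman estimate
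$\lambda^{3/2}\|e^{\lambda\psi}y\|_2\le C\|e^{\lambda\psi}\Delta y\|_2$ holds for large $\lambda$
and $y$ supported in $R_1\le|x-x_0|\le2R_2$ \cite[Chapter VIII]{hormander}. It extends to
$\mathsf H$-valued functions. Taking $y=\zeta(|x-x_0|/R_2)Y$ and letting $\lambda\to\infty$, we get
$Y=0$ for $|x-x_0|<R_2$.
\end{proof}

\subsection{Preliminary results}

\subsubsection{Decay and analyticity}
Our first goal is the following.

\begin{proposition}\label{prop:reg}
Let $Q$ be admissible and $u\in\cK_\Lambda(Q)$. Then $u$ extends to a bounded holomorphic function on
a strip $|\operatorname{Im}t|<\sigma$, with values in $H^{62}$, and
\begin{equation}\label{eq:decay}
|\partial_{t,x}^\beta u(t,x)|\le Ce^{-c|x|^{1/6}},\qquad t\in\R,\quad|\beta|\le60 .
\end{equation}
\end{proposition}

\noindent
The proof requires two lemmas. The first does not assume any localization. Let
$\Sigma_R=\{10R\le|x|\le20R\}$.

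\begin{lemma}\label{lem:wall}
Let $Q$ be admissible and let $u$ be a solution with $\sup_t\|u(t)\|_{H^1}\le\Lambda$. Let $R\ge10$ and
let $X\in C^2(\R)$ satisfy $X\ge R$ and $|X'|\le1$. If $X=R$ on disjoint intervals
$[t_j-R,t_j+R]\subset[t_-,t_+]$, then
\[
R^{-\alpha}\sum_j\|u(t_j)\|_{L^2(\Sigma_R)}^3\le C\sum_\pm\|u(t_\pm)\|_{L^2(|x|\ge X(t_\pm))}
+C\int_{t_-}^{t_+}\big(X^{-7/5}+|X''|\big)dt .
\]
\end{lemma}

\begin{proof}
Fix a unit vector $e$. The function $a=\ell A((x\cdot e-Y)/\ell)$ is convex in $(Y,\ell,x)$. For
$y\in\R$, let $a_y$ be its value at $Y=yX(t)$, $\ell=X(t)^{1/5}$, and set
\[
N_y(t)=\int\big(a_y-A(x\cdot e)\big)\rho+\int_0^t\!\!\int A'(x\cdot e)\,\mathbf j\cdot e,\qquad
\Gamma(t)=\max_{y\in\R}\big(N_y(t)-\Lambda^2X(t)(y-2)^2\big).
\]
Then $N_y'$ is the quantity $J$ of Lemma~\ref{lem:virial}. Fix $t$ and let $y$ be a maximum point. Since
$\partial_yN_y=-X\int|\nabla a_y|\rho$, such a point exists and satisfies
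$2\Lambda^2(2-y)=\int|\nabla a_y|\rho$. Hence $y\in[3/2,2]$, and $a_y$ vanishes for $x\cdot e\le X$. It
follows that $\Gamma$ is Lipschitz and
\begin{equation}\label{eq:Gamma1}
|\Gamma'(t)|\le C\|u(t)\|_{L^2(|x|\ge X(t))}\qquad\text{a.e.}
\end{equation}
By maximality, $N_{y+h/X}+N_{y-h/X}-2N_y\le2\Lambda^2h^2/X$. The corresponding second difference of
$a_y$ is nonnegative, and it is at least $h/2$ where $|x\cdot e-Y|\le h/4$, if $h\ge4\ell$. Thus
\begin{equation}\label{eq:slab}
\int_{|x\cdot e-Y|\le h}\rho\le Ch/X\qquad\text{for all }h\ge\ell .
\end{equation}
We now estimate the terms in Lemma~\ref{lem:virial} for this $y$. By \eqref{eq:slab},
$\int|\Delta^2a|\rho\le C\ell^{-2}X^{-1}$. In the double integral, only points within
$\ell+|x-x'|$ of the plane $x\cdot e=Y$ contribute. By \eqref{eq:hardy} and \eqref{eq:slab}, the pairs
with $|x-x'|\le\ell$ give at most $C\ell^{-1}(\ell/X)^{3/2}$. The pairs with $h\le|x-x'|\le2h$,
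$h=2^k\ell$, give at most $C\min(X^{-2},h^{-2})$, and the sum over $k$ is at most $CX^{-2}\log X$. The
potential $Q-U$ contributes ${\mathcal O}(X^{-2})$, and $|\ell''|\le|X''|+X^{-9/5}$. Finally
$-\nabla a\cdot\nabla U\ge0$, and $\nabla a=e$ for $x\cdot e\ge3X$. Therefore, at the time $t$,
\[
\frac{d^2}{dt^2}\big(N_y-\Lambda^2X(y-2)^2\big)\ge f(t):=
cX^{-1-\alpha}\int_{\{x\cdot e\ge3X,\ |x|\le30X\}}\rho\ -C\big(X^{-7/5}+|X''|\big).
\]
So $\Gamma$ is touched from below, at every point, by a $C^2$ function whose second derivative there
is at least $f$. As $f$ is continuous, $\Gamma''\ge f$ in the sense of distributions. We integrate this
inequality, use \eqref{eq:Gamma1} and sum over the six coordinate directions $e$. This bounds
$R^{-1-\alpha}\sum_j\int_{|t-t_j|\le R}\int_{6R\le|x|\le30R}\rho$ by the right hand side in the statement.

Let $\psi$ be a cutoff at scale $R$, equal to $1$ on $\Sigma_R$ and supported in $6R\le|x|\le30R$. The
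function $t\mapsto\|\psi u(t)\|_2$ has Lipschitz constant $C/R$. Hence
$\int_{|t-t_j|\le R}\|\psi u\|_2^2\,dt\ge cR\|\psi u(t_j)\|_2^3$, which concludes the proof.
\end{proof}

\begin{lemma}\label{lem:exp}
If $Q$ is admissible and $u\in\cK_\Lambda(Q)$, then $\mu(R)\le Ce^{-cR^{1/6}}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:wall} with a single time $t_1$ and a convex $X$ such that $|X'|=R^{-1/5}$ for
$|t-t_1|\ge2R$. Letting $t_\pm\to\pm\infty$ we get $\|u(t_1)\|^3_{L^2(\Sigma_R)}\le CR^{\alpha-1/5}$.
Summing over dyadic shells, $\mu(R)\le CR^{-1/8}$. By \eqref{eq:hardy},
\begin{equation}\label{eq:Phi}
\Phi(t,x)\le C|x|^{-1}+C\mu(|x|/2)^{1/2}.
\end{equation}
Assume that $\Phi\le C|x|^{-\varsigma}$, let $R$ be large, and let $(\varsigma,\delta)$ be either
$(1/16,1/10)$ or $(1,R^{-1/6})$. We claim that
\begin{equation}\label{eq:iter}
\mu\big((1+8\delta)R\big)\le CR^{-1/50}\mu(R).
\end{equation}
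The claim gives the lemma. Indeed, the first choice is allowed by \eqref{eq:Phi} and shows that $\mu$
decays faster than any power. Then the second choice is allowed, and
$\mu(R+8R^{5/6})\le\mu(R)/2$ for large $R$.

To prove \eqref{eq:iter}, put $\eta=\delta^{-3/2}R^{-\varsigma/2}$, so that $\eta^2\le\delta$. For
$t_0\in\R$ and $R'\in[R,4R]$ we use Lemma~\ref{lem:virial} with
\[
a(X,x)=\delta X\,A\Big(\frac{|x|-(1+\delta)X}{\delta X}\Big),\qquad
X(t)=\big(R'^2+\eta^2(t-t_0)^2\big)^{1/2}.
\]
This weight vanishes for $|x|\le X$ and equals $|x|-(1+\delta)X$ for $|x|\ge(1+2\delta)X$. The double
integral is at most $C(\delta X)^{-1}\int_{|x|\ge X}\Phi\rho$. Hence
\[
J'\ge-2\int\nabla a\cdot\nabla U\rho-C\mu(R)\big(X''+\delta^{-3}X^{-1-\varsigma}\big).
\]
The first term is nonnegative, the second has integral ${\mathcal O}(\eta\mu(R))$ over $\R$, and
$J(\pm\infty)=0$. We deduce, taking $R'=R$ for the second bound, that
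\begin{equation}\label{eq:two}
\Big|\int\nabla a(R',x)\cdot\mathbf j(t_0)\Big|\le C\eta\mu(R),\qquad
\frac1R\int_{|t-t_0|\le R}\int_{(1+4\delta)R\le|x|\le4R}\rho\le CR^\alpha\eta\mu(R).
\end{equation}
Now let
\[
\psi=\frac{a((1+4\delta)R,\cdot)-a((1+5\delta)R,\cdot)-a(3R,\cdot)+a((3+\delta)R,\cdot)}{\delta R}.
\]
By convexity in $X$ we have $0\le\psi\le1+\delta$. Moreover $\psi$ is supported in
$(1+4\delta)R\le|x|\le4R$ and equals $1+\delta$ for $(1+8\delta)R\le|x|\le3R$. The first bound in
\eqref{eq:two} gives $|\frac d{dt}\int\psi\rho|\le C\eta\mu(R)/(\delta R)$ at all times. With the second
bound, this yields
\[
\int_{(1+8\delta)R\le|x|\le3R}\rho(t_0)\le C\eta(R^\alpha+\delta^{-1})\mu(R)\le CR^{-1/50}\mu(R).
\]
Summing over the radii $(3/2)^kR$, $k\ge0$, we obtain \eqref{eq:iter}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
For $T\ge1$ let $[v]_T^2=\sup_{t_0}T^{-1}\int_{t_0}^{t_0+T}\|v\|_2^2\,dt$. Let $\psi(D)$ be the
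convolution in time with a measure of total variation at most $C$, and assume that $\psi=0$ on
$(-\lambda,\lambda)$. We claim that, for large $\lambda$, the function $v=\psi(D)u$ satisfies
\begin{equation}\label{eq:high}
\lambda^{1/2}[v]_T+[\nabla v]_T\le C[\jb x\psi(D)(\Phi u)]_T+Ce^{-cT^{1/6}} .
\end{equation}
Indeed, let $w\in H^1$ and $(\tau+\Delta-Q)w=f$ with $\tau\in\R$. The Pohozaev multiplier
$2x\cdot\nabla\bar w+3\bar w$ gives $\|\nabla w\|_2\le C\|w\|_2+C\|\jb xf\|_2$. Testing also with
$\bar w$ we get $|\tau|^{1/2}\|w\|_2+\|\nabla w\|_2\le C\|\jb xf\|_2$ for large $|\tau|$. We apply this
to the time Fourier transform of $\vartheta((t-t_0)/T)v$, where $\vartheta$ is a Schwartz function with
spectrum in $[-1,1]$ and $|\vartheta|\ge1$ on $[0,1]$. The term containing $\vartheta'$ is absorbed, since
$T^{-1}\|\jb xv\|_2\le2\|v\|_2+Ce^{-cT^{1/6}}$ by Lemma~\ref{lem:exp}. This proves \eqref{eq:high}.

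Let $\|f\|_*=\|\jb xf\|_2+\|\nabla f\|_2$. By \eqref{eq:hardy}, for each $i\in\{1,2,3\}$,
\begin{equation}\label{eq:tri}
\|\jb x\cN(f_1,f_2,f_3)\|_2\le C\|f_i\|_2\prod_{j\ne i}\|f_j\|_* .
\end{equation}
The operator $P_\lambda=1-\zeta(D/\lambda)$ annihilates $\cN(w,w,w)$ for $w=u-P_{\lambda/8}u$. So, for
$\psi(D)=P_\lambda$, the first term on the right of \eqref{eq:high} is at most $C[P_{\lambda/8}u]_T$.
By iteration,
\begin{equation}\label{eq:smooth}
[P_\lambda u]_T+[\nabla P_\lambda u]_T\le C_j\big(\lambda^{-j}+e^{-cT^{1/6}}\big)\qquad\text{for every }j.
\end{equation}

Take $\zeta_0\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\zeta_0(\cdot-k)=1$, and set
\[
u^k=\zeta_0(D-k)u,\qquad T_k=\jb k^7,\qquad
e_k=[u^k]_{T_k}+\jb k^{-1}[\nabla u^k]_{T_k}+e^{-2|k|}.
\]
By \eqref{eq:smooth}, $e_k\le C_j\jb k^{-j}$ for every $j$. The spectrum of $u^k$ has length at most $2$,
so $\sup_t\|u^k\|_2\le CT^{1/2}[u^k]_T$, and likewise for $\nabla u^k$. Using Lemma~\ref{lem:exp} for
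$|x|\ge T_k$ we get $\sup_t\|u^k\|_*\le C\jb k^{11}e_k$.

The function $\zeta_0(D-k)(\Phi u)$ involves the terms $\cN(u^{k_1},u^{k_2},u^{k_3})$ with
$|k_1-k_2+k_3-k|\le4$. Call $k'$ an index of largest modulus and $k'',k'''$ the other two. Then
$c\jb k\le\jb{k'}\le C\jb k\jb{k''}\jb{k'''}$, and therefore
$[u^{k'}]_{T_k}\le C\jb{k''}^4\jb{k'''}^4e_{k'}$. By \eqref{eq:high} and \eqref{eq:tri}, for large $|k|$,
\[
e_k\le C|k|^{-1/2}\sum e_{k'}\,\jb{k''}^{15}e_{k''}\,\jb{k'''}^{15}e_{k'''}+Ce^{-2|k|}.
\]
For $k_0$ large and $N\ge0$, let $S(N)=\sup_k\jb k^{20}e^{\min(|k|,N)/k_0}e_k$. This is finite and continuous
in $N$. Since $\min(|k|,N)$ is subadditive in $k$, distinguishing $|k|\le k_0$ from $|k|>k_0$ gives
$S(N)\le C+Ck_0^{-1/2}S(N)^3$, while $S(0)\le C$. For $k_0$ large enough, $S$ is thus bounded, and
$e_k\le Ce^{-|k|/k_0}$.

Consequently $u=\sum u^k$ is bounded and holomorphic in a strip, with values in $H^1$. Equation
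\eqref{eq:u} persists there with $\rho=u\tilde u$, where $\tilde u(t)=\overline{u(\bar t)}$. Cauchy
estimates and elliptic regularity give the $H^{62}$ bound in a smaller strip. Interpolation with
Lemma~\ref{lem:exp} gives \eqref{eq:decay}.
\end{proof}

\subsubsection{Removing the high frequencies}
Let $s=50$. For $R\ge1$ we set $\omega=\max(1,r/R)$ and
\[
\|W\|_R=\sum_{n\in\mathbb Z}\jb n^{s}\big\|\jb x^3\omega^{|n|}(|W_n|+|\partial_zW_n|)\big\|_\infty ,
\]
which is nonincreasing in $R$. Let $\mathcal T$ be the space of real $\chi\in C_c^\infty(\{r>0\})$ which are
trigonometric polynomials in $\theta$. On functions of $(t,z)$ we consider the Fourier multiplier
$\Pi=\mathbf 1_{(\Lambda+2,\infty)}(D)\,\zeta(2i\partial_z)$. For $\chi\in\mathcal T$ we define
\[
h_\chi(t,z)=\int_{\R^2}\chi u\,dx_1dx_2,\qquad
\cJ_\chi(u)=\Big\|\Pi\frac{h_\chi}{t+i}\Big\|_{L^2(\R^2)} .
\]
Like $d$, the functional $\cJ_\chi$ is continuous along convergent sequences of solutions with a common bound.

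\begin{proposition}\label{prop:det}
For all $\Lambda,M\ge1$ there is $R_0$ with the following property. Let $R\ge R_0$, let
$\chi\in\mathcal T$ be supported in $\{r\ge2R\}$, and set
\begin{equation}\label{eq:E}
E_m=m^{-s+3/4}\,\chi(x)\,(R/r)^m\cos m\theta,\qquad m\in\mathbb N .
\end{equation}
Then $\cJ_\chi(u)\to0$ as $m\to\infty$, uniformly for $u\in\cK_\Lambda(Q)$ and for all admissible
$Q=U+W+\gamma E_m$ with $\|W\|_R\le M$ and $\gamma\in[1/\Lambda,\Lambda]$.
\end{proposition}

\noindent
We first prove a weighted estimate for $\cL=i\partial_t+\Delta-U$. For $\nu\ge0$ let
\[
p_\nu(t,x)=\Big(1+|t|+\frac{r^2}{1+\nu}\Big)^{-1},\qquad
\|f\|_{(\nu)}=\sup_{t_0\in\R}\|p_\nu(t-t_0,x)f\|_{L^2(\R^4)} .
\]
For $\nu\ge1$, the weight $p_\nu$ is comparable to the modulus of
\[
\Theta(t,r)=\Big(t+i+\frac{ir^2}{4\nu-2}\Big)^{-1}.
\]

\begin{lemma}\label{lem:mor}
Let $\nu$ be large and $|n|\ge\nu$. Let $v=v_n\in C^2_b(\R^4)$ vanish for large $|x|$, and put
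$g=r^\nu v$ and $H=r^\nu\cL v$. Then
\begin{equation}\label{eq:mor1}
\nu\|r^{-1}\partial_rg\|_{(\nu)}+\nu^{1/2}\|\jb x^{-1-\alpha/2}g\|_{(\nu)}\le C\|H\|_{(\nu)} .
\end{equation}
If $n=\nu$, then for every $r_1>0$
\begin{equation}\label{eq:mor2}
\nu^{1/2}\big\|\Pi(\Theta g)|_{r=r_1}\big\|_{L^2_{t,z}}\le
C\big(\|\mathbf 1_{r>r_1}H\|_{(\nu)}+\|\jb x^{-1}g\|_{(\nu)}+\nu^{-1}\|H\|_{(\nu)}\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $H=\cM g$, where
\[
\cM=i\partial_t+\partial_z^2+\partial_r^2-\frac{2\nu-1}r\partial_r-q,\qquad
q=U+\frac{n^2-\nu^2}{r^2},\qquad-q_r\ge c\,r\jb x^{-2-\alpha}.
\]
Let $(\cdot,\cdot)$ be the real scalar product of $L^2_{t,z}$. If $f$ vanishes for large $r$, integration by
parts gives
\begin{equation}\label{eq:id}
\begin{split}
-\int_{r_1}^\infty(\cM f,f_r)\,dr={}&\frac12\Big[\big((i\partial_t+\partial_z^2-q)f,f\big)+(f_r,f_r)\Big]_{r=r_1}\\
&+\int_{r_1}^\infty\Big(\frac{2\nu-1}r(f_r,f_r)-\frac12(q_rf,f)\Big)dr .
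\end{split}
\end{equation}
Take $f=\Theta g$ and let $\|\cdot\|$ be the norm of $L^2(\R^4)$. The weight satisfies
$i\Theta_t=(2\nu-1)\Theta_r/r$ and $r|\Theta_r|+r^2|\Theta_{rr}|\le C|\Theta|$. By Hardy's inequality,
$\|r^{-2}f\|\le\|r^{-1}f_r\|$. Hence
\begin{equation}\label{eq:comm}
\|\cM f-\Theta H\|+\|r^{-1}\Theta g_r\|\le C\|r^{-1}f_r\| .
\end{equation}
Letting $r_1\to0$ in \eqref{eq:id} we get
\[
(2\nu-1)\|r^{-1}f_r\|^2+c\|\jb x^{-1-\alpha/2}f\|^2\le\|\cM f\|\,\|r^{-1}f_r\| .
\]
For large $\nu$, this and \eqref{eq:comm} give $\|r^{-1}f_r\|\le C\nu^{-1}\|\Theta H\|$, and then
\eqref{eq:mor1} by translation in time.

If $n=\nu$, then $q=U\le\Lambda$, so $i\partial_t+\partial_z^2-q\ge1$ as a form on the range of $\Pi$. Applying
\eqref{eq:id} to $\Pi f$ we find that the left hand side of \eqref{eq:mor2} is at most
$C\|\mathbf 1_{r>r_1}\cM\Pi f\|$. Now $\cM\Pi f=\Pi\cM f+[\Pi,U]f$. The kernel of $\zeta(2i\partial_z)$ is a
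Schwartz function and $|\partial_zU|\le C\jb x^{-1}$, so $\|[\Pi,U]f\|\le C\|\jb x^{-1}f\|$. Using
\eqref{eq:comm} again, we obtain \eqref{eq:mor2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
In this proof $C$ may depend on $M$, but not on $R$ or $\chi$, while $C'$ may also depend on $R$ and $\chi$. Write
$E=\gamma E_m$ and $\mathcal F=(W-\Phi)u$, so that $\cL u=\mathcal F+Eu$. Let $Z$ range over
$\{1,\partial_t,\partial_z,\partial_t\partial_z\}$. For a real parameter $N\in[0,m]$ we set
$\nu_n=\min(|n|,N)$, $f_n=\omega^{\nu_n}u_n$, and
\[
\beta_n=\sum_Z\big\|\jb x^{-1}\big(|Zf_n|+\jb n^{-1}|\partial_rZf_n|\big)\big\|_{(\nu_n)},\qquad
S=S(N)=\sup_n\jb n^s\beta_n .
\]
By \eqref{eq:decay}, $|Zu_n|+|\nabla Zu_n|\le C\jb n^{-s-2}e^{-c|x|^{1/6}}$. Thus $S$ is finite and continuous in
$N$, $S(0)\le C$, and
\begin{equation}\label{eq:ap}
\omega^{\nu_n}\big(|Zu_n|+|\nabla Zu_n|\big)\le C\jb n^{-s}e^{-c|x|^{1/6}}\qquad
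\text{if }r\le R\text{ or }|x|\ge\nu_n^7 .
\end{equation}
We write $\nu=\nu_n$. The first three steps show that $S(m)\le C$.

\smallskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{eq:source}
\|\omega^\nu Z\mathcal F_n\|_{(\nu)}\le C(1+S)^3\jb n^{-s}.
\end{equation}
We shall use the subadditivity of $n\mapsto\nu_n$ and the inequalities
\begin{equation}\label{eq:p}
p_\nu\le3p_{\nu'}\quad\text{if }\nu'\ge\nu/3,\qquad
p_\nu(t,x)\le\jb{x'}^2p_{\nu'}(t,x')\quad\text{for all }\nu',x' .
\end{equation}
The term $(Wu)_n=\sum_jW_ju_{n-j}$ then contributes at most $C\|W\|_RS\jb n^{-s}$.

For the nonlinear term, write $|x-x'|$ as a multiple of $|1-\varrho e^{i(\theta-\theta')}|$, where the factor and
$\varrho$ do not depend on the angles and $0\le\varrho\le r_</r_>$. The Taylor coefficients $c_l$ of
$(1-w)^{-1/2}$ are positive and decreasing. The $k$-th Fourier coefficient of
$|1-\varrho e^{i\theta}|^{-1}$ is $\varrho^{|k|}\sum_lc_lc_{l+|k|}\varrho^{2l}$, which is at most
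$\varrho^{|k|}$ times the mean value. Since $\omega(r)/\omega(r')\le r_>/r_<$, for every function $f=f_k$ we have
\begin{equation}\label{eq:green}
\omega^{\nu_k}|\cG*f|\le\cG*(\omega^{\nu_k}|f|).
\end{equation}
This also holds for $f$ with values in a Banach space. For a unit time interval $I$, let
$F_j(x)=\|f_j(\cdot,x)\|_{H^1(I)}$ and $F_j'(x)=\|\partial_zf_j(\cdot,x)\|_{H^1(I)}$. As $H^1(I)$ is an
algebra, \eqref{eq:green} gives, for $n_1-n_2+n_3=n$,
\[
\omega^\nu\|\cN(u_{n_1},u_{n_2},u_{n_3})\|_{H^1(I)}\le C\cN(F_{n_1},F_{n_2},F_{n_3}).
\]
The $z$-derivative is bounded by three such terms, each with a prime on one factor. Moreover,
\begin{equation}\label{eq:low}
\|\jb x^3F_j\|_{H^1}+\|\jb x^3F_j'\|_2\le C(1+S)\jb j^{43-s}.
\end{equation}
Indeed, for $|x|\ge\jb j^7$ we use \eqref{eq:ap}. For $|x|\le\jb j^7$ we use $\beta_j$, and we lose
$\jb j^{14}$ from $p_{\nu_j}$, $\jb j^{28}$ from $\jb x^4$ and $\jb j$ from $\partial_r$.

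Call $n'$ an index of largest modulus among $n_1,n_2,n_3$, and $n'',n'''$ the other two. Then
$|n'|\ge|n|/3$. At least one of the factors with indices $n'',n'''$ carries no prime, and is controlled in
$H^1$ by \eqref{eq:low}. Hence, for each of the above terms and every $t$,
\[
\|p_\nu(t,\cdot)\,\cN(\cdots)\|_2\le C(1+S)^2\jb{n''}^{-7}\jb{n'''}^{-7}
\big\|p_{\nu_{n'}}(t,\cdot)\jb x^{-1}(F_{n'}+F'_{n'})\big\|_2 .
\]
If $n'$ is the third index, this follows from the second inequality in \eqref{eq:hardy} and the first in
\eqref{eq:p}. Otherwise it follows from the remaining inequalities in \eqref{eq:hardy} and \eqref{eq:p}. We take
$t$ to be the center of $I-t_0$, take the $\ell^2$ norm over a partition of $\R$ into unit intervals, and sum
over $n'',n'''$. This gives \eqref{eq:source}.

\smallskip\noindent\emph{Step 2.} We single out the wave produced by $E$. Let $K_n=m^{3/4}\jb n^{-s}$. By
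\eqref{eq:decay} and $\jb n\le Cm\jb{|n|-m}$,
\begin{equation}\label{eq:Eu}
\omega^m|\partial^\beta_{t,z}(Eu)_n|\le C'm^{-s+3/4}\jb{|n|-m}^{-s}\le C'K_n,\qquad|\beta|\le4 .
\end{equation}
If $\nu<m/2$ we put $y_n=0$. If $\nu\ge m/2$ we put
\[
y_n=-\frac{\zeta(r/\sqrt m)}{2|n|}\int_0^\infty\Big(\frac{r_<}{r_>}\Big)^{|n|}(Eu)_n(t,r',\theta,z)\,r'dr' .
\]
Without the cutoff, this function solves $(\partial_{x_1}^2+\partial_{x_2}^2)y=(Eu)_n$. With or without the
cutoff, it vanishes for $|z|\ge C'$ and, by \eqref{eq:Eu},
\begin{equation}\label{eq:y}
\omega^\nu|\partial^\beta_{t,z}y_n|\le C'K_n/|n|,\qquad
\omega^\nu|\partial_r\partial^\beta_{t,z}y_n|\le C'K_n/\jb r,\qquad|\beta|\le4 .
\end{equation}
So, for large $m$, the function $\omega^\nu Z(\cL y_n-(Eu)_n)$ is bounded by $C'K_n/m$ and is supported in
$r\le2\sqrt m$, $|z|\le C'$. Hence
\begin{equation}\label{eq:res}
\|\omega^\nu Z(\cL y_n-(Eu)_n)\|_{(\nu)}\le C'm^{1/4}\jb n^{-s}\qquad\text{if }\nu\ge m/2 .
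\end{equation}
If $\nu<m/2$ the left hand side is at most $C'2^{-m/2}K_n$, because $\omega\ge2$ on the support of $\chi$.
Finally, by \eqref{eq:y}, the expression $\beta_n$ formed with $y_n$ in place of $u_n$ is at most
$C'm^{-1/5}\jb n^{-s}$.

\smallskip\noindent\emph{Step 3.} If $\nu\le R^{1/7}$, then \eqref{eq:ap} holds everywhere and
$\beta_n\le C\jb n^{-s}$. Otherwise we apply \eqref{eq:mor1} to
\[
v=R^{-\nu}\zeta(|x|/\nu^7)\,Z(u_n-y_n).
\]
On the support of $v$ we have $\jb x^{\alpha/2}\le C\nu^{1/10}$, so that
$\|\jb x^{-1}(|g|+|\partial_rg|)\|_{(\nu)}\le C\nu^{-2/5}\|H\|_{(\nu)}$. Note that $(r/R)^\nu\le\omega^\nu$,
with equality for $r\ge R$. We estimate $H$ by Steps 1 and 2. The commutator with the cutoff is controlled by
\eqref{eq:ap}, and $[\cL,\partial_z]=\partial_zU={\mathcal O}(\jb x^{-1})$ is controlled by $\beta_n$ and its
analogue for $y_n$. The regions $r\le R$ and $|x|\ge\nu^7$ are again covered by \eqref{eq:ap}. Altogether,
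\[
S(N)\le C+CR^{-2/35}(1+S(N))^3+C'm^{-1/10},\qquad0\le N\le m .
\]
We now fix $R_0$ large, depending only on $C$. By continuity in $N$, we get $S(m)\le C$ for all large $m$.

\smallskip\noindent\emph{Step 4.} Take $N=n=\nu=m$ and put $\delta_m=\gamma m^{-s+3/4}$. Fix $r_1$ such that
$\chi$ is supported in $r<r_1$. Let $g$ and $H$ correspond to $v=R^{-m}\zeta(|x|/m^7)u_m$. By
\eqref{eq:ap}, \eqref{eq:source}, \eqref{eq:Eu} and Step 3,
\[
\|\mathbf 1_{r>r_1}H\|_{(m)}+\|\jb x^{-1}g\|_{(m)}\le Cm^{-s}\le C\delta_mm^{-3/4},\qquad
\|H\|_{(m)}\le C'\delta_m .
\]
Then \eqref{eq:mor2} yields
\begin{equation}\label{eq:small}
\big\|\Pi(\Theta g)|_{r=r_1}\big\|_{L^2_{t,z}}\le C'\delta_mm^{-5/4}.
\end{equation}
Split $g=g^0+g^1$ with $g^0=(r/R)^my_m$. By \eqref{eq:mor1} and \eqref{eq:res},
$\|r^{-1}\partial_rg^1\|_{(m)}\le C'\delta_mm^{-3/2}$. Integrating from $r=0$ we get
$\|\Theta g^1|_{r=r_1}\|_{L^2_{t,z}}\le C'\delta_mm^{-3/2}$. On the other hand, by the definition of $y_m$,
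\[
g^0|_{r=r_1}=-\frac{\delta_me^{im\theta}}{8\pi m}\int_{\R^2}\chi u\,(1+e^{-2im\theta'})\,dx_1'dx_2'
=-\frac{\delta_me^{im\theta}}{8\pi m}\big(h_\chi+{\mathcal O}(1/m)\big),
\]
where the remainder has compact support in $z$. Since $(t+i)\Theta(t,r_1)=1+{\mathcal O}(1/m)$, we conclude from
\eqref{eq:small} that $\cJ_\chi(u)\le C'm^{-1/4}$.
\end{proof}

\subsubsection{Solutions with spectrum in a half-line}
The last ingredient uses a potential of limited smoothness.

\begin{proposition}\label{prop:half}
Let $Q$ be admissible and equal to $U+w(r)$ on a nonempty open set $\Omega\subset\{r>0\}$. Assume that
$w\in C^\kappa$ for some non-integer $\kappa>60$, and that $w$ is not of class $C^{\kappa+1}$ on any interval. Let
$u\in\cK_\Lambda(Q)$ and $\tau_0\in\R$. If $u(\cdot,x)$ has spectrum in $(-\infty,\tau_0]$ for all $x\in\Omega$, then $d(u)=0$.
\end{proposition}

\begin{proof}
If $u$ vanishes on $\R\times\Omega$, then $u=0$ by Lemma~\ref{lem:uc}. Otherwise we shrink $\Omega$ to a ball
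on whose closure $u(t_1,\cdot)$ does not vanish, for some real $t_1$. The function
$F=\Phi u=(Q-\Delta-i\partial_t)u$ also has spectrum in $(-\infty,\tau_0]$. By Proposition~\ref{prop:reg}, Schauder
estimates and the Poisson formula, $u$ and $F$ are holomorphic in a half-plane $\operatorname{Im}t>-\sigma$,
with values in $C^{\kappa+2}(\bar\Omega)$. Thus
\[
\Phi=F/u,\qquad\rho=-\Delta\Phi,\qquad\tilde u=\rho/u
\]
continue $\Phi$, $\rho$ and $\bar u$ meromorphically in $t$, with poles only at the zeros of $u$. The equations
$\pm i\partial_tv+\Delta v=(Q-\Phi)v$, for $v=u$ and $v=\tilde u$ respectively, persist.

\smallskip\noindent\emph{Step 1: the zeros of $u$.} Consider a closed disc in $\C_+$ and an open set of points $x$ for
which $u(\cdot,x)$ does not vanish on its boundary. The number of distinct zeros in the disc is bounded and
lower semicontinuous in $x$, hence locally constant on a dense open subset. There the zeros have locally
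constant multiplicities, and they are $C^{\kappa+2}$ functions of $x$ by the residue formula. Let $T(x)$ be one of
them. On a smaller dense open set, the order of $\tilde u$ at $T(x)$ is also locally constant, and
$\nabla T\cdot\nabla T$ is locally either nowhere zero or identically zero. Near such a point we can write
\[
u=(t-T)^ne^h,\qquad\tilde u=(t-T)^ke^{\tilde h},\qquad n\ge1,\quad k\in\mathbb Z .
\]
By the Cauchy formula, $h$ and $\tilde h$ are holomorphic in $t$ on a small disc, with values in $C^{\kappa+2}$
and $C^\kappa$ respectively. The equation for $u$ reads
\begin{equation}\label{eq:laurent}
Q-\Phi=n(n-1)\frac{\nabla T\cdot\nabla T}{(t-T)^2}+n\frac{i-\Delta T-2\nabla T\cdot\nabla h}{t-T}
+i\partial_th+\Delta h+\nabla h\cdot\nabla h .
\end{equation}
We claim that
\begin{equation}\label{eq:alt}
\text{either $\rho$ vanishes at $t=T(x)$, or $T$ is locally constant.}
\end{equation}
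If $\nabla T\cdot\nabla T\ne0$, we compare \eqref{eq:laurent} with the same formula for $\tilde u$ and get
$k(k-1)=n(n-1)$. Hence $n+k\in\{1,2n\}$, and $\rho=u\tilde u$ vanishes at $t=T$.

Assume now that $\nabla T\cdot\nabla T\equiv0$. Then $(t-T)\Phi$ is holomorphic in $t$, and by the Cauchy formula it
has values in $C^{\kappa+2}$. Taking the residue in \eqref{eq:laurent} we find
\begin{equation}\label{eq:residue}
\Delta T+2\nabla T\cdot(\nabla h)(T(x),x)\in C^{\kappa+2}.
\end{equation}
In particular $\Delta T\in C^{\kappa+1}$, so $T\in C^{\kappa+3}$. For $t$ on a small circle around $T$,
\eqref{eq:laurent} then gives $\Delta h-w(r)\in C^{\kappa+1}$. Let $w_2''=w$. Since
$\Delta w_2(r)=w+w_2'/r$, it follows that $h-w_2(r)$ has values in $C^{\kappa+3}$, on the circle and hence inside it. So
\eqref{eq:residue} becomes
\[
\Delta T+2(\partial_rT)\,w_2'(r)\in C^{\kappa+2}.
\]
We apply the operator $\nabla T\cdot\nabla$ to this function. From $\Delta(\nabla T\cdot\nabla T)=0$ we have
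$\nabla T\cdot\nabla\Delta T=-\sum_{j,l}(\partial_j\partial_lT)^2\in C^{\kappa+1}$. We are left with
$(\partial_rT)^2w(r)\in C^{\kappa+1}$. By the assumption on $w$, this forces $\partial_rT\equiv0$. Then
$(\partial_zT)^2+r^{-2}(\partial_\theta T)^2=0$ for $r$ in an interval, so $\nabla T\equiv0$. This proves
\eqref{eq:alt}.

When $T$ is constant, the polar part of \eqref{eq:laurent} does not depend on $x$, and $\rho=-\Delta\Phi$ has no
pole at $T$. So in both cases $\rho(\cdot,x)$ has no pole in the disc, for a dense set of $x$. The integrals
$\oint t^j\rho\,dt$ over the boundary of the disc are continuous in $x$. Hence $\rho(\cdot,x)$ has no pole in $\C_+$
for any $x\in\Omega$.

\smallskip\noindent\emph{Step 2: stationarity in $\Omega$.} Let $\tau(x)$ be the maximum of the spectrum of
$u(\cdot,x)$. It is finite and lower semicontinuous, hence continuous on a dense set. Fix $x$ in this set. Then
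the spatial derivatives of $u$ and $F$ at $x$ have spectrum in $(-\infty,\tau(x)]$. Since $u(\cdot,x)$ is
holomorphic across $\R$, its canonical factorization is $e^{-i\tau(x)t}BO$, with a Blaschke product $B$ and an
outer function $O$ \cite[Chapter II]{garnett}. Now $u^3\rho$ is a homogeneous cubic polynomial in $u$, $F$ and
their derivatives, so $B^3O^3\rho\in H^\infty(\C_+)$. As $\rho$ has no poles, $O^3\rho\in H^\infty(\C_+)$. By
Smirnov's theorem, the quotient of an $H^\infty$ function by an outer function belongs to $H^\infty$ if it is bounded
on $\R$. Hence $\rho(\cdot,x)\in H^\infty(\C_+)$. Being real on $\R$, it is constant.

By density, $\rho=|u(t_1,x)|^2>0$ on $\C_+\times\Omega$, so the first case in \eqref{eq:alt} does not occur.
Therefore $\nabla u/u$ has no poles, first for a dense set of $x$ and then, as above, for all $x$. The same
factorization gives $\nabla u/u\in H^\infty(\C_+)$ at the continuity points of $\tau$. Its real part on $\R$ is
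$\nabla\rho/2\rho$, so $\nabla u/u$ does not depend on $t$. Consequently $i\partial_tu=\lambda(t)u$ in $\Omega$, where
$\lambda=i\tilde u\,\partial_tu/\rho$ does not depend on $x$, is real on $\R$, and is bounded and holomorphic in a strip.

\smallskip\noindent\emph{Step 3: stationarity in $\R^3$.} Put $v=i\partial_tu-\lambda u$,
$\tilde v(t)=\overline{v(\bar t)}$ and $\psi=\partial_t\Phi+\lambda'$. In a strip, and for all $x\in\R^3$,
\[
(i\partial_t+\Delta-Q+\Phi)v=-i\psi u,\qquad(-i\partial_t+\Delta-Q+\Phi)\tilde v=i\psi\tilde u,\qquad
\Delta\psi=i(v\tilde u-u\tilde v).
\]
In $\Omega$ we have $v=\tilde v=0$, and then $\psi=0$ by the first equation. By Lemma~\ref{lem:uc}, $v=0$ everywhere. Thus
$u(t)$ differs from $u(0)$ by a phase, and $d(u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid} concluded]
For $L\in\mathbb N$ let $\cK^L(W)$ be the union of the sets $\cK_L(\gamma(b\jb x^{-\alpha}+W))$ over
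$\gamma\in[1/L,L]$. Suppose that $W_j\to W$ uniformly and that all the corresponding potentials are admissible for one
$\Lambda\ge L$. By Lemma~\ref{lem:exp}, every sequence $u_j\in\cK^L(W_j)$ has a subsequence converging to an element of
$\cK^L(W)$. So conditions of the form $\max_{\cK^L(W)}d<\delta$ or $\max_{\cK^L(W)}\cJ_\chi<\delta$ are stable under
small perturbations of $W$. In particular, the set
\[
\mathcal W_L=\Big\{W\in\mathcal S(\R^3,\R):\ \max_{\cK^L(W)}d<1/L\Big\}
\]
is open. If $W\in\mathcal W:=\bigcap_L\mathcal W_L$, every solution with a relatively compact orbit has $d(u)=0$, and is
therefore a standing wave. It remains to prove that $\mathcal W_L$ is dense.

Let $W^*\in C_c^\infty$. Choose $\Lambda\ge L$ such that $\gamma(b\jb x^{-\alpha}+W)$ is admissible whenever
$\gamma\in[1/L,L]$ and $|\partial^\beta(W-W^*)|\le\jb x^{-2}$ for $|\beta|\le60$. All the functions $W$ below satisfy this
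bound. For large $R$, the number $\|W^*\|_R$ is finite and does not depend on $R$. Call it $M^*$. Let $R_0$ be given by
Proposition~\ref{prop:det} for $M=L(M^*+1)$, and enlarge it so that $W^*$ is supported in $r<R_0$. Set
$\Omega=\{4R_0<r<5R_0,\ |z|<1\}$. Given an integer $K\ge60$, we shall find $W\in\mathcal W_L$ such that $W-W^*$ is supported
within distance $1$ of $\Omega$ and is arbitrarily small in $C^K$. This implies density.

Let $w$ be a $K$-th primitive of the nowhere differentiable function $\sum_{j\ge0}2^{-j}\cos(4^jr)\in C^{1/2}$. Let $W^0$ be
obtained by adding to $W^*$ a small nonzero multiple of $w(r)$, times an axisymmetric cutoff equal to $1$ on $\Omega$. We may
assume $\|W^0\|_{R_0}<M^*+1$. Take functions $\chi_j\in\mathcal T$, supported in $\Omega$, whose span is dense in
$L^2(\Omega)$.

Suppose that $u\in\cK^L(W^0)$ and $\cJ_{\chi_j}(u)=0$ for all $j$. The Fourier transform of $h_{\chi_j}/(t+i)$ in $z$ is
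continuous with values in $L^2_t$. Evaluating it at zero, we see that $(t+i)^{-1}\int\chi_ju\,dx$ has spectrum in
$(-\infty,\Lambda+2]$. By Smirnov's theorem the same holds for the bounded function $\int\chi_ju\,dx$, and by density and
continuity it holds for $u(\cdot,x)$, $x\in\Omega$. Proposition~\ref{prop:half}, with $\kappa=K+1/2$, gives $d(u)=0$. By
compactness, there are $j_0$ and $\delta>0$ such that
\begin{equation}\label{eq:finite}
\|W-W^0\|_\infty<\delta,\quad u\in\cK^L(W),\quad\max_{j\le j_0}\cJ_{\chi_j}(u)<\delta
\qquad\Longrightarrow\qquad d(u)<1/L .
\end{equation}

Fix $R_0<R_1<\dots<R_{j_0+1}<2R_0$. For $j=1,\dots,j_0$ we define $W^j=W^{j-1}+E_{m_j}$, where $E_{m_j}$ is given by
\eqref{eq:E} with $R=R_j$ and $\chi=\chi_j$. As $m_j\to\infty$, the function $E_{m_j}$ tends to zero in $C^K$. It also tends to
zero in $\|\cdot\|_{R_{j+1}}$, because its angular modes are $\pm m_j+{\mathcal O}(1)$ and $R_j<R_{j+1}$. So we can keep
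$\|W^j\|_{R_{j+1}}<M^*+1$ at each step. By Proposition~\ref{prop:det}, $\max_{\cK^L(W^j)}\cJ_{\chi_j}<\delta$ for large $m_j$.
By stability, the inequalities obtained in the previous steps are preserved. Finally we mollify $W^{j_0}-W^*$, which
preserves all of them. By \eqref{eq:finite}, the resulting $W$ belongs to $\mathcal W_L$.
\end{proof}

\section{Proof of Theorem \ref{thm:attr}}\label{sec:attr}

\subsection{Preliminary results}
For $V\in C(\R^3)$ and $L\in\mathbb N$, let $\mathcal B^L(V)$ be the set of bounded solutions of \eqref{eq:u} with $Q=\gamma V$ for
some $\gamma\in[1/L,L]$ and with $\sup_t\|u(t)\|_{H^1}\le L$. It is a compact metrizable space, on which the translations
$u\mapsto u(\cdot+t)$ act continuously.

\begin{lemma}\label{lem:omega}
Let $V$ be as in \eqref{eq:V} and $u\in\mathcal B^L(V)$. Then $d(u(\cdot+t))\to0$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
We consider $t\to+\infty$, the other case being the same. Fix $R\ge10$ and let $t_j\to\infty$ be a sequence along which
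$\|u(t)\|_{L^2(\Sigma_R)}$ tends to its upper limit. We may assume $t_{j+1}-t_j\ge10R$. Choose $X\ge R$ equal to $R$ on the
intervals $[t_j-R,t_j+R]$, and equal to a smoothed tent of slope $R^{-1/5}$ between two of them, so that
\[
X(t)\ge R+R^{-1/5}\big(\min_j|t-t_j|-3R\big),\qquad\int_{t_j}^{t_{j+1}}|X''|\le4R^{-1/5}.
\]
Then $\int_{t_j}^{t_{j+1}}X^{-7/5}\le CR^{-1/5}$, and Lemma~\ref{lem:wall} gives
\[
R^{-\alpha}\sum_{j=1}^k\|u(t_j)\|^3_{L^2(\Sigma_R)}\le C+CkR^{-1/5}.
\]
Dividing by $k$ and letting $k\to\infty$, we get $\limsup_{t\to\infty}\|u(t)\|^2_{L^2(\Sigma_R)}\le CR^{-1/8}$. Hence every
limit point of $u(\cdot+t)$ satisfies $\mu(R)\le CR^{-1/8}$, and its orbit is relatively compact in $L^2$. By
Theorem~\ref{thm:rigid} it is a standing wave. The assertion follows from the continuity of $d$.
\end{proof}

\noindent
Let $\mathcal P_L$ be the set of all $V\in C(\R^3)$ for which there is $T>0$ such that
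\begin{equation}\label{eq:PL}
\frac1T\int_0^Td(u(\cdot+t))\,dt<\frac1L\qquad\text{for every }u\in\mathcal B^L(V).
\end{equation}

\begin{lemma}\label{lem:PL}
The set $\mathcal P_L$ is open for locally uniform convergence, is invariant under the addition of constants, and contains all
the potentials \eqref{eq:V}.
\end{lemma}

\begin{proof}
If $V_j\to V$ locally uniformly, every sequence $u_j\in\mathcal B^L(V_j)$ has a limit point in $\mathcal B^L(V)$. So
\eqref{eq:PL} is an open condition for each fixed $T$. Adding a constant to $V$ multiplies the solutions by a phase, which
does not change $d$.

Let $V$ be as in \eqref{eq:V}, and suppose that for each $T$ some $u_T$ violates \eqref{eq:PL}. The time averages over $[0,T]$
of the Dirac masses at $u_T(\cdot+t)$ accumulate, as $T\to\infty$, at a translation invariant probability measure $\mathsf m$ on
$\mathcal B^L(V)$. It satisfies $\int d(u)\,\mathsf m(du)\ge1/L$. But this integral equals $\int d(u(\cdot+t))\,\mathsf m(du)$,
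which tends to zero by Lemma~\ref{lem:omega} and dominated convergence. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:attr} concluded}
A solution relaxes along any set $\mathcal D$ on which $d(u(\cdot+t))\to0$. Indeed, a weak limit point of $u(t)$ along
$\mathcal D$ is the initial value of a limit point of $u(\cdot+t)$, on which $d$ vanishes. Thus (i) follows from
Lemma~\ref{lem:omega}.

Now let $V\in\bigcap_L\mathcal P_L$. Every solution, for any $\eps$, belongs to $\mathcal B^L(V)$ for all large $L$. Applying
\eqref{eq:PL} on consecutive intervals, we see that the mean of $d(u(\cdot+t))$ over $[-T,T]$ tends to zero. Hence
$d(u(\cdot+t))\to0$ along a set of density one, and the solution relaxes along it. If $V$ is a trap, the conservation laws bound
$\int V|u|^2$. The orbit is then relatively compact in $L^2$, and its limit points have the same mass. By Lemma~\ref{lem:PL}
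and Baire's theorem, it remains to check that $\mathcal P_L$ meets every nonempty open subset of $C_0^k$ and of $\mathcal V$.

For $C^k_0$ this is clear, since the potentials \eqref{eq:V}, with all $b>0$, are dense there. Let $V_0\in\mathcal V$ and let $N$
be large. Take a smooth nondecreasing function $\psi$ with $\psi(y)=y$ for $y\le N$ and $\psi(y)=N+1$ for $y\ge N+2$. Then
$\psi(V_0)-N-1\in C_c^\infty$. So $\psi(V_0)$ can be approximated, uniformly together with any finite number of derivatives, by a
potential $V_1$ such that $V_1-N-1$ is of the form \eqref{eq:V}. By Lemma~\ref{lem:PL}, the trap
$V_1+A(|x|/R-2)$ belongs to $\mathcal P_L$ for large $R$. It is close to $V_0$ where $V_0\le N$, and it is at least $N-1$
elsewhere. Hence it can be made arbitrarily close to $V_0$ in $\mathcal V$. This proves (ii) and (iii). \qed

\begin{proof}[Proof of Corollary~\ref{cor:dyn}]
Let $t_j\to\infty$ in $\mathcal D$, with $x(t_j)\to x_*$, $v(t_j)\to v_*$ and $u^\eps(t_j)\rightharpoonup\phi$. The state $\phi$
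is stationary, so its current is integrable and divergence free. Hence $\operatorname{Im}\int\bar\phi\nabla\phi=0$. On the other
hand, by weak lower semicontinuity,
\[
\phi(x_*+\eps y)=e^{i\theta}\varphi(y)e^{iv_*\cdot y}+w(y),\qquad\|w\|_2^2+\|\nabla w\|_2^2\le\delta^2,
\]
for some $\theta\in\R$. Computing the momentum of the right hand side, and integrating by parts in one cross term, we get
$|v_*|\,\|\varphi\|_2^2\le2\|\varphi\|_2\,\delta+\delta^2$. This is the first assertion. For a periodic orbit,
$\limsup_{\mathcal D\ni t\to\infty}|v(t)|=\max|v|$, and the second assertion follows.
\end{proof}

\end{document}
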